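\documentclass[a4paper]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{conjecture}{Conjecture}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\SH}{\mathit{SH}}
\newcommand{\HF}{\mathit{HF}}
\newcommand{\CF}{\mathit{CF}}
\newcommand{\pol}{\mathrm{pol}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}

\begin{document}

\title{\textbf{Higher dilations via affine lines}}
\author{Claude}
\date{Autonomous unpublished manuscript}\maketitle

\begin{abstract}
Let $M$ be a smooth complex affine variety. We prove that three conditions on $M$ are equivalent: its log Kodaira dimension is $-\infty$; it is uniruled by affine lines; it admits a $k$-semi-dilation in the sense of Zhou for some $k$. Under a topological hypothesis, which holds for instance when $M$ has no even cohomology in positive degrees, we obtain a cyclic dilation, as conjectured by Li. It follows in all dimensions that having log Kodaira dimension $-\infty$ is a symplectic invariant, and that it excludes closed exact Lagrangian $K(\pi,1)$'s.
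\end{abstract}

\section{Introduction}

\subsection{Background}

Let $M$ be a smooth connected complex affine variety of dimension $n\geq1$. A closed embedding $M\subset\C^N$ makes it a Liouville manifold, which is independent of the embedding up to isomorphism \cite{se}. Thus $M$ has a symplectic cohomology $\SH^\ast(M)$, with a BV operator $\Delta$. It also has a log Kodaira dimension $\kappa(M)$, the Iitaka dimension of $K_X+D$, where $X$ is a smooth projective compactification whose boundary $D$ has simple normal crossings.

Seidel and Solomon \cite{ss} call a class $b\in\SH^1(M)$ a \textit{dilation} if $\Delta b=1$. For a \textit{quasi-dilation}, the equation holds up to an invertible element. Such classes constrain Lagrangian submanifolds strongly, but they have been found one family at a time: by Lefschetz fibrations \cite{ss}, by log PSS classes \cite{gp}, and by Koszul duality. The last method was used by Li \cite{li1} for the stabilized Milnor fibers of the $T_{p,q,r}$ singularities. He also proposed that Koszul duality between Fukaya categories should be reflected in a tame behaviour of symplectic cohomology. One would like to know which varieties are tame in this way.
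\bigskip

Quasi-dilations are too rare to answer this: the affine Fermat cubic threefold has none \cite{li2}. Li \cite{li2} and Zhou \cite{zh} therefore passed to the $S^1$-equivariant theory, where constant loops give a $\Q[u]$-linear map
\begin{equation}
\iota:H^\ast(M)[u^{-1}]\rightarrow\SH^\ast_{S^1}(M).
\end{equation}
A \textit{cyclic dilation} is a class in $\SH^1_{S^1}(M)$ which the connecting map of the Gysin sequence sends to an invertible element $h\in\SH^0(M)$. There is one with $h=1$ exactly when $\iota(1)=0$. We say that $M$ admits a \textit{semi-dilation} if
\begin{equation}\label{eq:semi}
\iota\Big(1+\sum_{j\geq0}c_ju^{-j}\Big)=0\quad\textrm{for some }c_j\in H^{>0}(M).
\end{equation}
In the terminology of \cite{zh}, this means a $k$-semi-dilation for some $k$.

\begin{conjecture}[Li \cite{li2}]\label{conjecture:li}
If $\kappa(M)=-\infty$, then $M$ admits a cyclic dilation.
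\end{conjecture}

The published evidence includes the Fermat cubic \cite{li2}, the Fermat hypersurfaces of degree at most $n$ and other Brieskorn varieties \cite{zh}, and manifolds built from these by products and Lefschetz fibrations. In the opposite direction, Zhou showed, using work of McLean \cite{mc}, that a semi-dilation forces $M$ to be covered by affine lines, so that $\kappa(M)=-\infty$. A general existence theorem must therefore include the algebraic statement that $\kappa(M)=-\infty$ produces affine lines. For surfaces this is a theorem of Miyanishi--Sugie \cite{ms}, extended to the quasi-projective case by Keel--McKernan \cite{km}.

\paragraph{Conventions}
\begin{itemize}
\item Coefficients are in $\Q$, and $E[u^{-1}]$ stands for $E\otimes\Q[u,u^{-1}]/u\Q[u]$. We do not assume $c_1(M)=0$, so Floer complexes are in general $\mathbb{Z}/2$-graded.
\item We choose the embedding $M\subset\C^N$ so that the closure $X\subset\mathbb{P}^N$ is smooth and $D=X\setminus M=\sum D_i$ has simple normal crossings. This is possible by resolution of singularities. The hyperplane section at infinity is an ample divisor $A$ with support $D$.
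\item An \textit{affine line} is a non-constant polynomial map $\C\rightarrow M$. It need not be an embedding. Its degree is that of the polynomial map to $\C^N$.
\end{itemize}

\subsection{Main result}

\begin{theorem}\label{theorem:main}
For a smooth connected affine variety $M$ of positive dimension, the following are equivalent:
\begin{itemize}
\item[(i)] $\kappa(M)=-\infty$;
\item[(ii)] an affine line passes through the general point of $M$;
\item[(iii)] $M$ admits a semi-dilation.
\end{itemize}
\end{theorem}

The implication (iii)$\Rightarrow$(i) is Zhou's. We prove (i)$\Rightarrow$(ii)$\Rightarrow$(iii), the second step in a sharp form. Let $d(M)\in\mathbb{N}\cup\{\infty\}$ be the least degree of an affine line through the general point. Write $\HF^\ast_{S^1}(\lambda)$ for the equivariant Floer cohomology of the Hamiltonian $\lambda|x|^2/2$ on $M$, with loops of period $2\pi$; see Section \ref{section:Floer}.

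\begin{theorem}\label{theorem:slope}
Let $e\geq1$ be an integer. A relation of the form (\ref{eq:semi}) holds in $\HF^\ast_{S^1}(e+\frac12)$ if and only if $e\geq d(M)$.
\end{theorem}

We briefly describe the methods. The implication (i)$\Rightarrow$(ii) adapts the argument of Miyaoka--Mori \cite{mm}, with the logarithmic dimension count used by Keel--McKernan. The additional point is that, because $M$ is affine, every fixed point of the deformation bubbles off an affine line. We have not found the statement in the literature for $n\geq3$.

The implication (ii)$\Rightarrow$(iii) is an affine analogue of the Koll\'ar--Ruan theorem on uniruled projective manifolds \cite{ru}. As there, non-vanishing comes from the curves of least degree through a general point. We count Floer planes with a pole. These are the thimbles with tangency conditions of Ganatra--Pomerleano \cite{gp}, who need hypotheses on $(X,D)$ to control sphere bubbling. We take limits in $\C^N$ instead of $X$, so that bubbling only lowers the order of the pole, as in Givental's spaces of polynomial maps \cite{gi}. Compactness then follows from a linear estimate in the style of Floer--Hofer \cite{fh}. An analytic version of the Drinfeld--Grinberg--Kazhdan theorem \cite{dr} shows that the order drops only in real codimension two, however singular the space of poles may be. No virtual techniques are used.

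\subsection{Applications}

Consider the following hypothesis.
\begin{itemize}
\item[(T)] $H^{2j}(M)=0$ for $0<2j<n$. If $n$ is even, $H_n(M)$ is spanned by closed, oriented, \textit{Spin}, exact Lagrangian submanifolds.
\end{itemize}
It holds for rationally acyclic varieties, for odd-dimensional varieties which are homotopy equivalent to a wedge of $n$-spheres, and whenever the reduced homology is spanned by Lagrangian vanishing cycles.

\begin{corollary}\label{corollary:cyclic}
Assume (T). Then $M$ admits a cyclic dilation with $h=1$ if and only if $\kappa(M)=-\infty$. In that case, if $c_1(M)=0$, the wrapped Fukaya category $\mathcal{W}(M)$ is exact Calabi--Yau.
\end{corollary}

\paragraph{Remark} Without (T) we do not control the classes $c_j$ in (\ref{eq:semi}). For such varieties we prove the version of Conjecture \ref{conjecture:li} with semi-dilations, and its literal form remains open. The next two applications need no hypothesis.
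\bigskip

McLean \cite{mc} asked how much of the log Kodaira dimension is a symplectic invariant, and proved its invariance for acyclic surfaces.

\begin{corollary}\label{corollary:invariance}
Let $M$ and $M'$ be smooth connected affine varieties of the same dimension, with $\kappa(M)=-\infty$. If a Liouville domain of $M'$ embeds exactly in $M$, then $\kappa(M')=-\infty$. In particular this holds if $M'$ is symplectomorphic to $M$.
\end{corollary}

\begin{corollary}\label{corollary:aspherical}
If $\kappa(M)=-\infty$, then $M$ contains no closed exact Lagrangian $K(\pi,1)$. If moreover $M$ is defined over $\R$, no compact component of $M(\R)$ is aspherical.
\end{corollary}

For exact tori in certain affine conic bundles, the first statement was proved in \cite{li3}.

\section{Equivariant symplectic cohomology}

This section fixes a model for the equivariant theory and lists the facts that we quote.

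\subsection{The Borel construction}\label{section:Borel}

We follow \cite{se,bo}. Let $S^1=\R/2\pi\mathbb{Z}$ act on the unit sphere $S^\infty\subset\C^\infty$ by scalars. The function $\phi(w)=\sum j|w_j|^2$ has critical circles $S^1\cdot e_j$, $j\geq0$. One uses Hamiltonians $H_{t,w}$ such that
\begin{equation}
H_{t,e^{i\tau}w}=H_{t+\tau,w}.
\end{equation}
They are invariant under the shift $w\mapsto(0,w)$, and near $S^1\cdot e_j$ they equal $H_{t+\arg w_j}$ for a fixed non-degenerate $H_t$.

The complex is $\CF^\ast_{S^1}(H)=\CF^\ast(H)[u^{-1}]$, where $yu^{-j}$ stands for the $S^1$-orbit of the pair formed by a periodic orbit $y$ and $e_j$. The differential counts rigid pairs $(\eta,v)$, where $\eta'=\nabla\phi(\eta)$ and $v:\R\times S^1\rightarrow M$ solves
\begin{equation}\label{eq:Floer}
\partial_sv+J\partial_tv+\nabla H_{t,\eta(s)}(v)=0.
\end{equation}
The input is at $s=+\infty$ and the output at $s=-\infty$. Pairs are taken up to translation and up to the rotation $(\eta,v)\mapsto(e^{i\tau}\eta,v(\cdot,\cdot+\tau))$. Continuation maps are defined by letting $H$ depend on $s$. The group $\SH^\ast_{S^1}(M)$ is the direct limit over Hamiltonians which are linear at infinity, and $\iota$ is the continuation map from small slope.

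\subsection{Dilations}

Since $\ker\iota$ is a $\Q[u]$-module, $M$ admits a semi-dilation as soon as $\ker\iota$ contains an element whose restriction to a point is non-zero in $\Q[u^{-1}]$. We use the following known results.
\begin{itemize}
\item[(D1)] Viterbo transfer to an exactly embedded Liouville domain commutes with $\iota$ and with restriction in cohomology. Hence such a domain inherits a semi-dilation \cite[Section 3]{zh}.
\item[(D2)] If a smooth affine variety $M$ admits a semi-dilation, then $\kappa(M)=-\infty$ \cite{zh,mc}.
\item[(D3)] For a closed manifold $L$, Viterbo's isomorphism identifies $\SH^\ast(T^\ast L)$ with the homology of the free loop space $\mathcal{L}L$, with suitably twisted coefficients. It identifies the map from $H^\ast(L)$ with the inclusion of constant loops \cite{ab}. If $L\subset M$ is exact, oriented and \textit{Spin}, there is likewise a map $\SH^\ast_{S^1}(M)\rightarrow H^{S^1}_{n-\ast}(\mathcal{L}L)$. Its composition with $\iota$ is restriction to $L$, followed by Poincar\'e duality and the inclusion of constant loops; see \cite{li2}.
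\item[(D4)] If $M$ is Weinstein and $c_1(M)=0$, then $\mathcal{W}(M)$ is exact Calabi--Yau if and only if $M$ admits a cyclic dilation \cite[Section 2.3]{li2}.
\end{itemize}

\section{Cyclic dilations and Lagrangian submanifolds}

Assuming Theorem \ref{theorem:main}, we deduce the three corollaries.

\begin{proof}[Proof of Corollary \ref{corollary:cyclic}]
A cyclic dilation with $h=1$ is a semi-dilation, which gives one direction. Conversely, let $\kappa(M)=-\infty$ and take a relation (\ref{eq:semi}). As $\iota$ preserves parity, we may assume that the $c_j$ are even. Since $H^{>n}(M)=0$, hypothesis (T) shows that they vanish if $n$ is odd, and lie in $H^n(M)$ if $n$ is even.

In the even case, take $L$ as in (T) and compose the map of (D3) with the projection $H^{S^1}_\ast(\mathcal{L}L)\rightarrow H_\ast^{S^1}(\mathit{pt})=\Q[u^{-1}]$. This sends $\iota(1)$ to $0$ and $\iota(c_ju^{-j})$ to $\pm\langle c_j,[L]\rangle u^{-j}$. So $\langle c_j,[L]\rangle=0$ for all such $L$, and $c_j=0$. Thus $\iota(1)=0$. The last assertion is (D4).
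\end{proof}

\begin{proof}[Proof of Corollary \ref{corollary:invariance}]
Combine Theorem \ref{theorem:main} with (D1). A symplectomorphism between Liouville manifolds of finite type can be deformed to an exact one \cite[Lemma 11.2]{ce}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corollary:aspherical}]
Let $L\subset M$ be closed and exact. By (D1), $T^\ast L$ admits a semi-dilation. If $L$ is aspherical, the space of contractible loops is homotopy equivalent to $L$. By (D3), $H^\ast(L)$ then maps isomorphically onto the contractible summand of $\SH^\ast(T^\ast L)$. Filtering by powers of $u$, we see that $\iota$ is injective for $T^\ast L$, a contradiction. If $M\subset\C^N$ is defined over $\R$, the standard Liouville form vanishes on $M(\R)$, so its compact components are exact Lagrangians.
\end{proof}

\section{Affine lines}

We prove (i)$\Rightarrow$(ii), and then describe the lines of least degree. Let $U_e\subset M$ be the constructible set of points $f(0)$, where $f$ is an affine line of degree at most $e$. Condition (ii) says that some $U_e$ is dense, and $d(M)$ is the least such $e$.

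\subsection{Bend and break}

\begin{lemma}\label{lemma:movable}
If $\kappa(M)=-\infty$, there is a family of irreducible curves $C$ covering $X$ with $(K_X+D)\cdot C<0$.
\end{lemma}
\begin{proof}
Let $A'$ be a general hyperplane section and let $\varepsilon>0$ be small and rational. The divisor $B=D-\varepsilon A+\varepsilon A'$ is big and $\Q$-linearly equivalent to $D$, and $(X,B)$ is Kawamata log terminal. For such a pair, if $K_X+B$ is pseudo-effective then it has an effective multiple \cite[Theorem D]{bchm}. So $K_X+D$ is not pseudo-effective. By \cite[Theorem 0.2]{bdpp}, it is negative on some covering family of curves.
\end{proof}

\begin{proposition}\label{proposition:bend}
Let $f:C\rightarrow X$ be a map from a smooth projective curve, with image not contained in $D$. Put $\alpha=A\cdot f_\ast C$, and assume that $\delta=-(K_X+D)\cdot f_\ast C>0$. Then $f(c)\in U_e$ for all but finitely many $c\in C$, where $e=\lfloor 2n\alpha/\delta\rfloor$.
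\end{proposition}
\begin{proof}
Put $C^\circ=f^{-1}(M)$, and spread everything out over a finitely generated subring of $\C$. Consider pairs consisting of $c\in C^\circ$ and an affine line of degree at most $e$ with value $f(c)$ at $0$. They form a scheme of finite type, whose image in $C^\circ$ is constructible. It suffices to show that this image is infinite in the closed fibers. So we work over an algebraically closed field $\Bbbk$ of characteristic $p$, and show that every dense open subset of $C^\circ$ contains a point $c$ with $f(c)\in U_e$.

Let $g$ be the genus of $C$. Replace $f$ by its composition with a power of Frobenius of degree $q$. Let $b$ be the largest integer with $nb<q\delta+n(1-g)$. For large $q$ we have $b\geq q\delta/2n$. Choose distinct points $c_1,\dots,c_b$ in the given open set, and put $x_j=f(c_j)$.

The space of maps $f':C\rightarrow X$ with $f'(c_j)=x_j$ has dimension at least
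\begin{equation}
-K_X\cdot f_\ast C+n(1-g)-nb
\end{equation}
at $f$ \cite[Theorem II.1.7]{ko}. Requiring $f'$ to send the subscheme $f^\ast D_i$ into $D_i$ imposes $D_i\cdot f_\ast C$ equations. Near $f$, it forces $f'^\ast D_i=f^\ast D_i$, because these divisors have the same degree. By the choice of $b$, the remaining space has positive dimension. So there are a smooth connected curve $T$ and a non-constant family of maps
\begin{equation}
F:T\times C^\circ\rightarrow M,\qquad F(T\times\{c_j\})=x_j.
\end{equation}
Let $\overline T$ be the smooth completion of $T$. A regular function on $\overline T\times C^\circ$ is constant along $\overline{T}$. Therefore some coordinate of $F$ has a pole along $\{t_0\}\times C^\circ$ for some $t_0\in\overline T\setminus T$.

Complete the function field of $T$ at $t_0$, and let $\mathbb{K}$ be an algebraic closure of the completion. It has an absolute value with residue field $\Bbbk$. In a local parameter $z$ at $c_j$, write
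\begin{equation}
F=x_j+\sum_{k\geq1}a_kz^k,\qquad a_k\in\mathbb{K}^N.
\end{equation}
The norms $|a_k|$ are bounded, and because of the pole some of them exceed $1$. Hence we can choose $\pi\in\mathbb{K}$ with $|\pi|=\min_k|a_k|^{-1/k}<1$. The coefficients of $F(\pi\zeta)$ are integral and tend to zero, and at least one of the non-constant terms has norm $1$. Its reduction is thus a non-constant polynomial $g_j(\zeta)$ over $\Bbbk$. It satisfies the equations of $M$, and $g_j(0)=x_j$. So $g_j$ is an affine line.

Choose a linear function $L$ over $\Bbbk$ with $\deg L(g_j)=\deg g_j$ for all $j$. By Weierstrass preparation, $L\circ F$ has at least $\deg g_j$ zeros among the $\mathbb{K}$-points of $C$ which reduce to $c_j$. It has at most $q\alpha$ zeros in all. So $\deg g_j\leq q\alpha/b\leq2n\alpha/\delta$ for some $j$.
\end{proof}

Apply Proposition \ref{proposition:bend} to the normalizations of the general curves of Lemma \ref{lemma:movable}. The number $e$ is constant in the family, so $U_e$ is dense. This proves (i)$\Rightarrow$(ii).

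\subsection{Lines of least degree}

Assume $d=d(M)<\infty$. Let $V$ be the space of polynomials $a_1\zeta+\dots+a_d\zeta^d$ with $a_k\in\C^N$. It has dimension $K=Nd$, and $\C^\ast$ acts on it by rescaling $\zeta$. For $x_0\in M$, put
\begin{equation}
P=\{a\in V\setminus\{0\}\mid x_0+a(\zeta)\in M\textrm{ for all }\zeta\}.
\end{equation}
This is a closed $\C^\ast$-invariant subvariety of $V\setminus\{0\}$. Write $T^{\log}=T_X(-\log D)$.

\begin{lemma}\label{lemma:free}
For general $x_0$, the set $P$ is non-empty. Every $f=x_0+a$ with $a\in P$ has degree exactly $d$ and satisfies $H^1(\mathbb{P}^1,f^\ast T^{\log}(-0))=0$.
\end{lemma}
\begin{proof}
Divide the variety of affine lines of degree exactly $d$ into finitely many smooth connected strata. Choose $x_0\in U_d\setminus U_{d-1}$ to be a regular value of $f\mapsto f(0)$ on every stratum. Along a stratum, the lines extend to a family of maps $\mathbb{P}^1\rightarrow X$. These meet each $D_i$ only at $\infty$, with constant multiplicity. So tangent vectors to the stratum are sections of $f^\ast T^{\log}$, and they span its fiber at $0$. All summands of this bundle therefore have non-negative degree.
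\end{proof}

It follows that $P$ is smooth, with tangent spaces $H^0(\mathbb{P}^1,f^\ast T^{\log}(-0))$.

\section{Floer theory in affine space}\label{section:Floer}

We set up Floer theory on $M$ with its integrable complex structure $J$ and Hamiltonians of quadratic growth. Fix an integer $d\geq1$, define $V$ as above, and put $\lambda=d+\frac12$. Let $0<\mu\leq\frac12$ and $x_0\in M$.

\subsection{The a priori estimate}

Let $\rho=|x|^2/2$. For $x\in M$, write $x=x^T+x^\perp$ for the components tangent and normal to $M$. Then $\nabla\rho=x^T$.

\begin{lemma}\label{lemma:radial}
$|x^\perp|=o(|x|)$ as $|x|\rightarrow\infty$ on $M$.
\end{lemma}
\begin{proof}
If the semialgebraic set $\{|x^\perp|\geq\varepsilon|x|\}$ were unbounded, the curve selection lemma would give an arc $x(t)=t^{-a}(x_1+O(t))$ in it, with $a>0$ and $x_1\neq0$. But $-tx'(t)/a$ is tangent to $M$ and differs from $x(t)$ by $o(|x(t)|)$.
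\end{proof}

All our Hamiltonians have the form
\begin{equation}
H=\ell(s)(\rho+h_{s,t,w}),
\end{equation}
where $h$ is compactly supported in $M$, is equivariant as in Section \ref{section:Borel}, and satisfies $|\nabla h|\leq1$. The \textit{profile} $\ell:\R\rightarrow[0,\lambda]$ is constant near each end. We require that, for some $s_0\in[-\infty,\infty]$,
\begin{equation}
\ell=\lambda\textrm{ for }s\leq s_0,\qquad\ell\leq\tfrac12\textrm{ for }s\geq s_0+1.
\end{equation}
Put $\zeta=e^{s+it}$. We allow three kinds of ends.
\begin{itemize}
\item If $\ell>0$ near an end, $v$ converges to a periodic orbit there.
\item If $\ell=0$ near $-\infty$, then $v$ extends holomorphically over $\zeta=0$ with value $x_0$. We call this a \textit{cap}.
\item If $\ell=0$ near $+\infty$, we require $\ell=0$ for all $s\geq-1$, and $v=\sum_{k\leq d}a_k\zeta^k$ there. We call this a \textit{pole}, and write $\pol(v)=a_1\zeta+\dots+a_d\zeta^d\in V$.
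\end{itemize}

\begin{lemma}\label{lemma:estimate}
There is a constant $C$, depending only on $M$, $x_0$ and $d$, with the following properties.
\begin{itemize}
\item[(a)] A solution of (\ref{eq:Floer}) without a pole satisfies $|v|\leq C$.
\item[(b)] A solution with a pole satisfies $|v|\leq C(1+|\pol(v)|)$ for $s\leq0$.
\item[(c)] If in addition $s_0\geq-4$, then $|\pol(v)|\leq C$.
\end{itemize}
\end{lemma}
\begin{proof}
As a map to $\C^N$, the solution satisfies
\begin{equation}
\partial_sv+i\partial_tv+\ell v=\ell E,\qquad E=v^\perp-\nabla h(v).
\end{equation}
By Lemma \ref{lemma:radial}, $|E|\leq\varepsilon|v|+C_\varepsilon$ for every $\varepsilon>0$. Let $m$ and $m'$ be the suprema over $s$ of the $L^2(S^1)$-norms of $v$ and $E$. If there is a pole, take the suprema over $s\leq0$; otherwise put $\pol(v)=0$. Both are finite.

The Fourier modes satisfy $v_k'=(k-\ell)v_k+\ell E_k$. We solve these equations as follows.
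\begin{itemize}
\item For $k<0$, and for $1\leq k\leq d$ on $s\leq s_0+1$, integrate from $-\infty$.
\item For $k>d$, and for $1\leq k\leq d$ on $s\geq s_0+1$, integrate from the right. Without a pole, $v_k$ is bounded at $+\infty$. With a pole, $v_k(0)$ is a coefficient of $\pol(v)$, or zero.
\end{itemize}
In each case, outside an interval of length one, $|k-\ell|\geq\frac12$ and $k-\ell$ has the sign that gives decay. So all the Green's functions are bounded by $C_1e^{-|s-s'|/2}$, with $C_1$ depending only on $d$. By Minkowski's inequality, the non-zero modes contribute at most $C_2(m'+|\pol(v)|)$ to $m$.

The zero mode solves $v_0'=-\ell v_0+\ell E_0$ with $\ell\geq0$. Integrating from $-\infty$ gives $|v_0|\leq|x_0|+\sup|E_0|$. Altogether
\begin{equation}
m\leq C_3(1+|\pol(v)|+\varepsilon m+C_\varepsilon).
\end{equation}
Choosing $C_3\varepsilon\leq\frac12$ bounds $m$ by a multiple of $1+|\pol(v)|$. Since $|\bar\partial v|\leq C_4(1+|v|)$, interior elliptic estimates turn this into a uniform bound. When there is a pole, we use them for $s\leq-\frac12$, and apply the maximum principle to $\zeta^{-d}v$ for larger $s$. This proves (a) and (b).

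In case (c), the modes $1\leq k\leq d$ can be integrated from $-\infty$ all the way to $s=0$. Then $\pol(v)$ drops out of the estimate for $m$, and it is itself bounded by a multiple of $m$.
\end{proof}

Elliptic bootstrapping in $\C^N$ now bounds all derivatives of $v$, so there is no bubbling. The energy is bounded as well (on $s\leq0$, if there is a pole). Indeed, $\omega$ is exact, $\eta$ has bounded length, and $H$ depends explicitly on $s$ only over a set of bounded length. Sequences of solutions with bounded $\pol$ therefore subconverge to broken solutions.

Keeping $J$ fixed, we achieve non-degeneracy and regularity by perturbing $h$, as in \cite{fhs}. The profiles $\ell\equiv\mu$ and $\ell\equiv\lambda$ define complexes $\CF^\ast_{S^1}(\mu)$ and $\CF^\ast_{S^1}(\lambda)$. A non-increasing profile from $\lambda$ to $\mu$ defines a continuation map
\begin{equation}
c:\CF^\ast_{S^1}(\mu)\rightarrow\CF^\ast_{S^1}(\lambda).
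\end{equation}

\subsection{Comparison with symplectic cohomology}

\begin{lemma}\label{lemma:comparison}
For large $R$, these complexes and the map $c$ are those of Hamiltonians of slopes $\mu$ and $\lambda$ on the completion of the Liouville domain $M^\mathrm{in}=M\cap\{|x|\leq R\}$.
\end{lemma}
\begin{proof}
The Liouville form $\theta$ satisfies $\theta\circ J=\frac12d\rho$, and the Liouville field is $\frac12x^T$. Let $r$ be the Liouville coordinate which equals $\rho$ on $\partial M^\mathrm{in}$. Along that hypersurface, $dr=|x|^2|x^T|^{-2}d\rho$. By Lemma \ref{lemma:radial}, for large $R$ we can change $\rho$ in a thin collar to a function $\rho'$ which equals $r$ near the boundary and satisfies $|\nabla\rho'-\nabla\rho|\leq\varepsilon|x|$.

Lemma \ref{lemma:estimate}(a) holds for $\rho'$ on $M^\mathrm{in}$, with a constant independent of $R$. So for large $R$ the functions $\rho$ and $\rho'$ give the same orbits and cylinders, and none of them meets the collar. In particular, neither $\lambda$ nor any slope in $(0,\frac12]$ corresponds to a closed Reeb orbit.

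Extend $\rho'$ by $r$ to the completion, and extend $J$ so that it is cylindrical at infinity. Along $\partial M^\mathrm{in}$, the form $\theta\circ J$ is a positive multiple of $dr$. So the integrated maximum principle \cite[Lemma 7.2]{as} keeps all cylinders inside $M^\mathrm{in}$.
\end{proof}

Hence $\iota$ factors through $c$.

\subsection{Restriction to a point}

Choose $h_0$ so that $\rho+h_0$ is Morse--Smale, and take $x_0$ in the open dense set of points that flow down to a local minimum. We use $h=h_0$, independent of $t$ and $w$, both for $\CF^\ast_{S^1}(\mu)$ and for a cap profile rising from $0$ to $\mu$. Counting rigid pairs $(\eta,v)$ in which $v$ has a cap and an input orbit defines
\begin{equation}
\epsilon:\CF^\ast_{S^1}(\mu)\rightarrow\Q[u^{-1}].
\end{equation}
A pair contributes to $u^{-j}$ when $\eta$ converges to $S^1\cdot e_j$ at $-\infty$.

\begin{lemma}\label{lemma:small}
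For small $\mu$ we have $\HF^\ast_{S^1}(\mu)=H^\ast(M)[u^{-1}]$, and $\epsilon$ induces restriction to $x_0$.
\end{lemma}
\begin{proof}
This is the classical reduction to Morse theory \cite{sz}. By Lemma \ref{lemma:estimate}, all solutions lie in a compact set independent of $\mu$. The difference $v'=v(s,t+\tau)-v(s,t)$ has zero mean in $t$ and satisfies $|\partial_sv'+i\partial_tv'|\leq C'\mu|v'|$. For small $\mu$, the estimate for non-zero modes gives $v'=0$. So solutions are gradient lines. They are regular, because the linearized operators are invertible on the non-zero modes.

The moduli spaces of pairs $(\eta,v)$ are now products. The rigid ones have $\eta$ constant. They give the Morse differential and the count of gradient lines starting at $x_0$.
\end{proof}

\section{Discs with a pole}

We show that, in moduli spaces of dimension at most one, the order of the pole cannot drop.

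\subsection{Local structure}

Put $z=\zeta^{-1}$, so that $\{s\geq0\}$ is the punctured closed unit disc. Let $\cO$ be the Banach algebra of holomorphic functions of class $W^{1,4}$ on the disc, and let $\cA=z^{-d}\cO^N$. Let $\cZ\subset\cA$ be the set of maps with values in $M$. Let $\cZ^\circ\subset\cZ$ be the open subset where the pole has order exactly $d$.

\begin{lemma}\label{lemma:smooth}
$\cZ^\circ$ is a complex submanifold of $\cA$. Its tangent space at $\gamma$ consists of the holomorphic sections of $\gamma^\ast T^{\log}$.
\end{lemma}
\begin{proof}
An element of $\cZ^\circ$ extends to a holomorphic disc in $X$, which depends continuously on it and meets $D$ only at the centre. Its intersection numbers $m_i$ with the $D_i$ are locally constant. Conversely, a nearby disc having contact order at least $m_i$ with each $D_i$ at the centre meets $D$ nowhere else, and so lies in $\cZ^\circ$. Holomorphic discs in $X$ form a complex Banach manifold, on which taking a finite jet at the centre is a submersion. Since $D$ has normal crossings, the contact conditions define a submanifold of the jet space. Their linearization gives the stated tangent space.
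\end{proof}

The whole space $\cZ$ is singular in general, but its singularities are finite-dimensional.

\begin{proposition}\label{proposition:chart}
Let $\gamma_0\in\cZ$ extend holomorphically across the boundary circle. There is a holomorphic chart $\Psi$ for $\cA$ near $\gamma_0$ in which $\cZ$ is a product $\cB\times Y$. Here $\cB$ is a ball in $\cO^n$, and $Y$ is an analytic subset of a finite-dimensional complex manifold. Moreover:
\begin{itemize}
\item[(a)] $\pol(\Psi(b,y))$ is independent of $b\in\cB$;
\item[(b)] at $\gamma=\Psi(b,y)$, the derivative $\partial_b\Psi$ is multiplication by an $N\times n$ matrix $Q(z)$, which depends continuously on $(b,y)$ and whose columns are a basis of $T_{\gamma(z)}M$ for $|z|=1$.
\end{itemize}
\end{proposition}
\begin{proof}
The ring $\mathcal{R}$ of germs of holomorphic functions along the closed disc is a principal ideal domain. Since $M$ is smooth and affine, finitely many polynomial vector fields on $\C^N$ tangent to $M$ span $TM$. Likewise, the differentials of generators of its ideal span the conormal bundle. Evaluated along $\gamma_0$, these generate free $\mathcal{R}[z^{-1}]$-modules of ranks $n$ and $N-n$.

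Taking combinations with coefficients in $\mathcal{R}$, we obtain $z$-dependent vector fields $\xi_1,\dots,\xi_n$ tangent to $M$, and equations $G=(G_1,\dots,G_{N-n})$ vanishing on $M$. For every $z\neq0$, the $\xi_j$ are a basis of $T_{\gamma_0(z)}M$, and $dG$ has rank $N-n$ at $\gamma_0(z)$. After multiplication by a power of $z$, they define holomorphic maps $\xi_j:\cA\rightarrow\cO^N$ and $G:\cA\rightarrow\cO^{N-n}$.

For small $b\in\cO^n$, let $\Phi_b$ be the time-one flow of $\sum b_j\xi_j$ near $\gamma_0$. It acts pointwise in $z$, so it preserves both $\cZ$ and its complement. It also preserves $\pol$, because the vector field takes values in $\cO^N$. The complex
\begin{equation}
\cO^n\xrightarrow{\ \xi(\gamma_0)\ }\cA\xrightarrow{\ dG\ }\cO^{N-n}
\end{equation}
is given by matrices over $\mathcal{R}$, and is short exact at each $z\neq0$. By the Smith normal form, the first map is injective, its image has a closed complement $\mathcal{K}$, and $dG|_\mathcal{K}$ is Fredholm.

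By the inverse function theorem, $\Psi(b,y)=\Phi_b(\gamma_0+y)$ is a chart, defined on a product of balls in $\cO^n\times\mathcal{K}$. In it $\cZ=\cB\times Y$, where $Y=\{y\mid\gamma_0+y\in\cZ\}$. Properties (a) and (b) hold after shrinking the balls.

Near $\gamma_0$ we have $\cZ=G^{-1}(0)$. Indeed, for $|z|=1$ the equations $G$ cut out $M$ near $\gamma_0(z)$, and a disc with boundary in $M$ lies in $M$ by the identity theorem. So $Y$ is the zero set of a holomorphic Fredholm map. It is therefore analytic in a finite-dimensional submanifold of $\mathcal{K}$.
\end{proof}

By (a), in such a chart $\cZ^\circ=\cB\times Y^\circ$, where $Y^\circ=Y\cap\{a_d\neq0\}$. By Lemma \ref{lemma:smooth}, $Y^\circ$ is smooth. For every irreducible component $Y_\alpha$ of $Y$ which meets $Y^\circ$, write $Y_\alpha\setminus Y^\circ$ as a countable union of complex submanifolds $Y'$. These satisfy
\begin{equation}\label{eq:drop}
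\dim_\C Y'<\dim_\C Y_\alpha.
\end{equation}
As $\cA$ is separable, countably many charts cover all the points $\gamma_0$ to which Proposition \ref{proposition:chart} applies. Fix such a cover. We call the resulting countably many submanifolds $\Psi(\cB\times Y')$ the \textit{boundary strata}.

\subsection{Moduli spaces}

Let $S^{2K-1}\subset S^\infty$ be the unit sphere of $\C^K$, which is invariant under the gradient flow of $\phi$. Index the coordinates of $\C^K$ as $w_{k,l}$, with $1\leq k\leq d$ and $1\leq l\leq N$. The map
\begin{equation}
\sigma_0:\C^K\rightarrow V,\qquad\sigma_0(w)=\sum_{k=1}^d(w_{k,1}^k,\dots,w_{k,N}^k)\,\zeta^k
\end{equation}
is finite, surjective and $\C^\ast$-equivariant. Let $\sigma:S^{2K-1}\rightarrow V\setminus\{0\}$ be a small $S^1$-equivariant perturbation of a large multiple of $\sigma_0$, chosen so that
\begin{equation}\label{eq:large}
|\sigma|>C,
\end{equation}
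where $C$ is the constant of Lemma \ref{lemma:estimate}.

Take a profile with a pole which is positive on $-2<s<-1$, or a one-parameter family of such profiles. Let $\cS$ be either $\cZ^\circ$ or a boundary stratum. Define $\cM(\cS)$ to be the space of pairs consisting of a gradient line $\eta:(-\infty,0]\rightarrow S^{2K-1}$ and a solution $v$ of (\ref{eq:Floer}), such that
\begin{equation}\label{eq:constraint}
v|_{s\geq0}\in\cS,\qquad\pol(v)=\sigma(\eta(0)),\qquad\eta(-\infty)=e_j\textrm{ for some }j.
\end{equation}
For $\cS=\cZ^\circ$, the last condition just selects one representative from each orbit of the rotation.

\begin{proposition}\label{proposition:compact}
For generic $h$ and $\sigma$, the parts of $\cM(\cZ^\circ)$ of expected dimension $0$ and $1$ are oriented manifolds. Every sequence in them subconverges to a broken solution whose component with a pole again has $v|_{s\geq0}\in\cZ^\circ$.
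\end{proposition}
\begin{proof}
Regard $v$ as a map on $s\leq0$ whose boundary value agrees with that of an element of $\cS$. Suppose that, locally, $\cS=\Psi(\cB\times Y'')$ for a manifold $Y''$. Glue $v^\ast TM$ to the trivial bundle of rank $n$ over the disc by the matrix $Q$, and let $D_{v,Q}$ be the resulting Cauchy--Riemann operator. By Proposition \ref{proposition:chart}(b), the linearized problem is $D_{v,Q}$ with finitely many additional variables and constraints. It is therefore Fredholm, and the expected dimension is
\begin{equation}\label{eq:index}
\mathrm{ind}\,D_{v,Q}+2\dim_\C Y''+\textrm{terms independent of }\cS.
\end{equation}
For $\cS=\cZ^\circ$ one can equivalently glue in $T^{\log}$, by Lemma \ref{lemma:smooth}. The operator is complex linear over the disc, so the usual coherent orientations apply.

The rotation acts freely on $S^{2K-1}$. So the value $\sigma(\eta(0))$ can be varied arbitrarily, and so can $\nabla h$ near any point of $v$ with $-2<s<-1$. An element of the cokernel of the universal linearized operator then vanishes on an open set, and hence everywhere by unique continuation. By the Sard--Smale theorem, generic data make all of the countably many spaces $\cM(\cS)$ regular.

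Let $(\eta_i,v_i)$ be a sequence in a part of $\cM(\cZ^\circ)$ of dimension at most $1$. Since $\sigma$ is bounded, Lemma \ref{lemma:estimate} gives a subsequence converging to a broken solution. The discs $\gamma_i=v_i|_{s\geq0}$ converge in $\cA$ to some $\gamma\in\cZ$, which extends holomorphically to $s>-1$. After rotating the sequence by a fixed angle, the limiting component with a pole satisfies the last two conditions of (\ref{eq:constraint}).

Suppose $\gamma\notin\cZ^\circ$, and work in one of our charts containing $\gamma$. Passing to a subsequence, all the $\gamma_i$ lie over a single component $Y_\alpha$. Then $\gamma$ lies in a boundary stratum $\Psi(\cB\times Y')$ with $Y'\subset Y_\alpha\setminus Y^\circ$. The matrices $Q$ converge on the boundary circle, so $\mathrm{ind}\,D_{v,Q}$ is additive under the breaking as usual. By (\ref{eq:drop}) and (\ref{eq:index}), the broken solution has total expected dimension at most $1-2<0$. This contradicts regularity.
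\end{proof}

The remaining ends of the one-dimensional spaces arise from breaking along periodic orbits. This takes place away from the pole, and ordinary Floer gluing describes it.

\section{Counting affine lines}

We now prove Theorem \ref{theorem:slope} and complete the proof of Theorem \ref{theorem:main}.

\subsection{Construction of the semi-dilation}

Let $d=d(M)<\infty$. Choose $x_0$ and $\mu$ so that Lemmas \ref{lemma:free} and \ref{lemma:small} hold. Take a profile with a pole which equals $\mu$ for $s\leq-2$, with the data of $\CF^\ast_{S^1}(\mu)$ on that region. Counting the rigid elements of $\cM(\cZ^\circ)$, each weighted by $yu^{-j}$ where $(y,e_j)$ is its limit at $-\infty$, defines
\begin{equation}
W\in\CF^\ast_{S^1}(\mu).
\end{equation}
By Proposition \ref{proposition:compact}, the count is finite and $W$ is a cocycle.

\begin{lemma}\label{lemma:exact}
$c(W)$ is exact.
\end{lemma}
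\begin{proof}
For $T\geq0$, insert the continuation data on $[-T-4,-T-3]$, and use the data of $\CF^\ast_{S^1}(\lambda)$ to the left of this interval. Consider the one-dimensional parametrized moduli spaces. As $T\rightarrow\infty$, their ends give $c(W)$. At $T=0$ we have $s_0=-4$, so every solution has $|\pol(v)|\leq C$ by Lemma \ref{lemma:estimate}(c). By (\ref{eq:large}), the moduli space at $T=0$ is empty. By Proposition \ref{proposition:compact}, all other ends come from a cylinder breaking off at $-\infty$. So $c(W)$ is, up to sign, the differential of the count of rigid parametrized solutions.
\end{proof}

\begin{lemma}\label{lemma:nonzero}
$\epsilon(W)\neq0$.
\end{lemma}
\begin{proof}
Insert the cap data on $[-T-4,-T-3]$, and let $T$ decrease from $\infty$ to $0$. Then multiply the profile by a parameter $\nu$ which decreases from $1$ to $0$. Lemma \ref{lemma:estimate}(b) holds uniformly throughout, and Proposition \ref{proposition:compact} applies for $\nu>0$.

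At $\nu=0$, a solution with $v|_{s\geq0}\in\cZ$ is a polynomial map $v=x_0+\pol(v)$, and $\pol(v)=\sigma(\eta(0))\neq0$. So $\pol(v)\in P$. By Lemma \ref{lemma:free}, the pole has order exactly $d$, so no boundary stratum occurs. The linearized operator with the point constraint is the Dolbeault operator of $v^\ast T^{\log}(-0)$, which is surjective by the same lemma.

For generic $\sigma$, the map $\sigma$ is transverse to $P$, and
\begin{equation}
\Sigma=\sigma^{-1}(P)/S^1\subset\mathbb{CP}^{K-1}
\end{equation}
is a closed oriented submanifold, possibly with components of different dimensions. We may also assume that it is transverse to the cells formed by the points which flow down to $[e_j]$. The closure of such a cell is a linear subspace of complex codimension $j$.

The moduli spaces at $\nu=0$ are thus regular, and they carry their complex orientations. The cobordism shows that the coefficient of $u^{-j}$ in $\epsilon(W)$ is the intersection number of $\Sigma$ with that linear subspace, up to a sign depending only on $j$. It remains to see that $[\Sigma]\neq0$ in rational homology.

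The map $\sigma_0$ induces a finite surjective morphism from $\mathbb{CP}^{K-1}$ to the weighted projective space $(V\setminus\{0\})/\C^\ast$. This is an isomorphism on rational cohomology, and $\sigma$ induces a homotopic map. The class $[\Sigma]$ is Poincar\'e dual to the pullback of the class of $P/\C^\ast$. The latter is a non-empty projective subvariety, and each of its components has positive degree. So its class is non-zero.
\end{proof}

By Lemma \ref{lemma:small}, $[W]$ is an element of $H^\ast(M)[u^{-1}]$. Its restriction to a point is non-zero by Lemma \ref{lemma:nonzero}, and it vanishes in $\HF^\ast_{S^1}(d+\frac12)$ by Lemma \ref{lemma:exact}. Multiplying by a power of $u$ and by a scalar gives a relation of the form (\ref{eq:semi}). By Lemma \ref{lemma:comparison}, it persists for all larger slopes and in $\SH^\ast_{S^1}(M)$.

This proves the ``if'' part of Theorem \ref{theorem:slope} and the implication (ii)$\Rightarrow$(iii). Together with Section 4 and (D2), it completes the proof of Theorem \ref{theorem:main}.

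\subsection{Sharpness}

Let $e<d(M)$, and apply Section \ref{section:Floer} with $d=e$ and a point $x_0\notin U_e$. We show that $\epsilon$ factors through $c$ on cohomology. This rules out a relation (\ref{eq:semi}) at slope $\lambda=e+\frac12$.

Consider caps whose profile vanishes for $s\leq0$ and equals $\lambda$ for $s\geq1$. Consider also the profiles which vanish for $s\leq0$, equal $\lambda$ on $[1,T]$ and equal $\mu$ for $s\geq T+1$, where $T\geq1$. Finally, deform the profile with $T=1$ on $[0,2]$ to the one defining $\epsilon$. Given a uniform bound on solutions, the first profile defines a chain map $\epsilon':\CF^\ast_{S^1}(\lambda)\rightarrow\Q[u^{-1}]$, and the others define a homotopy from $\epsilon'\circ c$ to $\epsilon$.

To obtain the bound, write $v=x_0+\sum_{k\geq1}a_k\zeta^k$ on $|\zeta|\leq1$, and put $a=\max_{1\leq k\leq e}|a_k|$. Repeat the proof of Lemma \ref{lemma:estimate}, but integrate the modes $1\leq k\leq e$ forwards from $s=0$ as far as $T+1$, and from $+\infty$ beyond that point. This gives $|v|\leq C'(1+a)$. In particular $|a_k|\leq C'(1+a)$ for all $k$.

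Suppose that $a\rightarrow\infty$ along a sequence, and put $\varrho=\min_{1\leq k\leq e}|a_k|^{-1/k}$. Then $\varrho\rightarrow0$ and $a\leq\varrho^{-e}$. In $v(\varrho\zeta)$, the coefficients with $1\leq k\leq e$ have norm at most $1$, with equality for one of them. Those with $k>e$ have norm at most $2C'\varrho^{k-e}$. A subsequence therefore converges to an affine line of degree at most $e$ through $x_0$, which is impossible. So $a$ is bounded, and the proof of Theorem \ref{theorem:slope} is complete.

\end{document}
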